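\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\mathsf{dist}}
\newcommand{\ball}{\mathsf{B}}
\newcommand{\hi}{\mathsf{hi}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\tO}{\tilde O}
\newcommand{\ceil}[1]{\lceil #1\rceil}

\title{Semi-Streaming Reachability and Shortest Paths\\ Below $\sqrt n$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{semi-streaming} algorithm reads the edges of an $n$-vertex graph in one or more passes, in an arbitrary order, and has $\tO(n)$ bits of memory. For directed reachability and for exact shortest paths, it has been open whether $n^{1/2-\Omega(1)}$ passes suffice. We show that they do for reachability in all directed graphs, and for shortest paths in undirected graphs and in acyclic graphs.

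Our main result computes single-source reachability, the strongly connected components and their topological order in $O(n^{0.382})$ passes. The previous bound for reachability was $n^{1/2+o(1)}$ [Jambulapati, Liu, Sidford, 2019; Assadi, Jambulapati, Jin, Sidford, Tian, 2022]. The new bound also holds for exact single-source distances in weighted acyclic graphs.

We further compute exact single-source distances in weighted undirected graphs in $\tO(n^{2/5})$ passes. Even without weights, the previous bound was $\tO(\sqrt n)$ [Chang, Farach-Colton, Hsu, Tsai, 2020].
\end{abstract}

\tableofcontents

\section{Introduction}

In the semi-streaming model \cite{FKMSZ05}, the vertex set of a graph $G=(V,E)$ is known in advance, its edges arrive one at a time, and the algorithm may keep $\tO(n)$ bits, where $n=|V|$. The stream can be read repeatedly. The central question for a given problem is how many \emph{passes} it requires.

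Some path problems are well understood in this model. Undirected connectivity takes one pass, and so does an $O(\log n)$-approximation of undirected distances \cite{FKMSZ05}. For every constant $\varepsilon>0$, single-source distances in undirected graphs can be $(1+\varepsilon)$-approximated in polylogarithmically many passes \cite{BFKL21}. Once the edges are directed or the distances must be exact, the known bounds are far apart.

For directed reachability, breadth-first search takes $O(n)$ passes. Building on Fineman \cite{Fin18}, Jambulapati, Liu and Sidford \cite{JLS19} gave a parallel algorithm of depth $n^{1/2+o(1)}$,  which yields a semi-streaming algorithm with $n^{1/2+o(1)}$ passes \cite{AJJST22}. It adds shortcuts that reduce the diameter. Shortcuts achieving diameter $\tO(n^{1/3})$ exist \cite{KP22}, but they have proved hard to construct in decentralized models; see Bodwin and Samborska \cite{BS26}. As for lower bounds, $\Omega(\log n/\log\log n)$ passes are necessary for reachability \cite{GO16} and for topological sorting \cite{CGMV20}.

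For exact distances in undirected graphs, Elkin \cite{Elk17} used $O(n/k)$ passes and $O(nk)$ space. Chang, Farach-Colton, Hsu and Tsai \cite{CFHT20} obtained $\tO(\sqrt n)$ passes with $\tO(n)$ space for unweighted graphs. The parallel algorithms for weighted graphs in \cite{RHMGZ23,CF23} again have depth $n^{1/2+o(1)}$. To our knowledge, no semi-streaming algorithm with $n^{1/2-\Omega(1)}$ passes was known for reachability or for exact distances.

\subsection{Our results}

All our algorithms are randomized and correct with high probability. Edge weights are integers bounded by a polynomial in $n$.

\paragraph{Directed graphs.} Let $\alpha^*=\frac{3-\sqrt5}{2}<0.382$.

\begin{theorem}\label{thm:dir}
For every constant $\delta>0$, the following can be computed in $O(n^{\alpha^*+\delta})$ passes and $\tO(n)$ space, given a directed graph $G$ and a vertex $s$:
\begin{enumerate}
\item the strongly connected components of $G$, in topological order;
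\item a tree directed away from $s$ that spans all vertices reachable from $s$;
\item if $G$ is acyclic and has nonnegative weights, the exact distances from $s$.
\end{enumerate}
\end{theorem}

Assadi et al.\ \cite{AJJST22} use reachability to find a maximum bipartite matching in $n^{3/4+o(1)}$ passes. Their argument now gives a smaller exponent.

\begin{corollary}\label{cor:match}
A maximum matching of a bipartite graph can be computed in $O(n^{0.691})$ passes and $\tO(n)$ space.
\end{corollary}

\paragraph{Undirected graphs.} The same method applies to undirected distances, with a slightly larger exponent.

\begin{theorem}\label{thm:undir}
Given an undirected graph with positive weights and a vertex $s$, the exact distances from $s$ and a shortest-path tree can be computed in $\tO(n^{2/5})$ passes and $\tO(n)$ space.
\end{theorem}

The usual route, which stores a hopset and spends one pass per hop, cannot give Theorem~\ref{thm:undir}. Some weighted undirected graphs have no exact hopset of size $\tO(n)$ with hopbound $n^{1/2-\Omega(1)}$ \cite{BH23}. We do not obtain exact distances in directed graphs with cycles, and we do not claim that our exponents are optimal.

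\subsection{Technical overview}

Our algorithms resemble the scheme with which Tan and Zhang \cite{TZ23}, extending Bodwin and Vassilevska Williams \cite{BV21}, construct additive and sublinear additive spanners. It has three parts, the first of which we adapt for undirected graphs.
\begin{itemize}
\item Cover the graph by clusters of almost linear total size, and cut every shortest path into segments hosted by single clusters.
\item Inside every cluster, solve the problem recursively for a small set of terminals or demand pairs only. Use a random sample to hit the sets that are large.
\item Use the improved construction as the inner one, and iterate toward a fixed point.
\end{itemize}
In a spanner, the bound on total size limits the number of edges. In a stream, it lets many clusters share the same passes. The obstacle is that the spanner loses an additive term in each cluster, whereas we must cross each cluster exactly.

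\subsubsection{Crossing a cluster in two passes}

Sample each vertex of a $b$-vertex cluster as a \emph{landmark} with probability $1/t$, and compute the distances to and from the landmarks inside the cluster. This can be done before the search from $s$ arrives. When it does arrive, we learn the distances from $s$ to the landmarks at once. The triangle inequality then gives an upper and a lower bound for every other vertex, as in Goldberg and Harrelson \cite{GH05}.

We show that these bounds single out $\tO(bt)$ edges which contain all but one edge of a shortest path to each vertex, starting from a vertex whose distance is already known. Given a guess for the distance of $v$, count the upper bounds that the guess would improve, and the lower bounds that it would match or improve. For a typical $v$, the first count is small if the guess is at least the true distance, and the second is small if the guess is below it. So we can afford to store, at every vertex, as many edges as the smaller count, maximized over all guesses. Along a shortest path one count falls and the other rises, and an edge can be missed only where they cross.

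This lemma is the main new ingredient. The sampling bound in it is the one used for bunches by Thorup and Zwick \cite{ThZ05}. Weighing ancestors against descendants is also central to \cite{Fin18,JLS19}.

\subsubsection{Directed graphs}

Suppose first that $G$ is acyclic with a known topological order. Take as clusters $n^{2/5}$ intervals of $n^{3/5}$ vertices, and let $t=n^{2/5}$. Each cluster is crossed in $O(1)$ passes and $\tO(n)$ space. Its landmark distances occupy $\tO(n^{4/5})$ space and take $\tO(n^{1/5})$ passes to find by a direct method. We can therefore prepare $n^{1/5}$ clusters at a time, for a total of $\tO(n^{2/5})$ passes. Finding the landmark distances recursively turns an exponent $\alpha$ into $1/(3-\alpha)$, and $\alpha^*$ is the limit of this iteration.

For a general graph we start from an arbitrary order. Ball growing, with backward edges of length $1$ and forward edges of length $0$, needs only the acyclic algorithm. It produces a new order with half as many backward edges in expectation.

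\subsubsection{Undirected graphs}

Here the clusters come from ball growing at every scale. We run a Dijkstra search with a variable step, in the spirit of radius stepping \cite{BGST16}. Each step uses the largest scale at which the clusters on the frontier are small, and it is charged to the large clusters of the next scale.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:land} proves the lemma on landmarks. Sections~\ref{sec:dag} and~\ref{sec:dir} prove Theorem~\ref{thm:dir} and Corollary~\ref{cor:match}, and Section~\ref{sec:undir} proves Theorem~\ref{thm:undir}.

\section{Preliminaries}\label{sec:prelim}

The letter $n$ always denotes the number of vertices of the original input, and $\tO$ hides powers of $\log n$. ``With high probability'' means with probability at least $1-n^{-c}$ for a constant $c$ of our choice. We invoke polynomially many such statements, so we may assume that all of them hold. The stream does not depend on our random choices.

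Subroutines run on graphs whose edges are determined by the current stream item and by stored data, such as induced subgraphs, reversals and contractions. Several subroutines can read the same pass, and then their space adds up. Graphs are simple, except that a contraction may present the same edge repeatedly; we never store two copies.

Weights lie in $\{0,\dots,W\}$ with $W=n^{O(1)}$. They are positive in undirected graphs, where an edge is regarded as two opposite arcs. We put $L=nW+1$. An \emph{ordered DAG} is an acyclic graph with a topological order held in memory.

\paragraph{Labelings.} A \emph{labeling} of a graph $F$ is a map $a:V(F)\to\{0,\dots,L\}$. Its \emph{completion} is
\[
d(v)=\min_{u}\ \bigl(a(u)+\dist_F(u,v)\bigr).
\]
If $a(s)=0$ and all other labels are $L$, then $d(v)=\min\{\dist_F(s,v),L\}$, which determines the distances from $s$. Always $d(y)\le d(x)+\dist_F(x,y)$. A path is \emph{tight} if $d(y)=d(x)+w(x,y)$ for each of its edges $(x,y)$. Tight paths are shortest paths, and every vertex is the end of a tight path from a vertex $u$ with $d(u)=a(u)$.

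Our algorithms keep estimates $\ell\ge d$. To \emph{relax} $(x,y)$ is to replace $\ell(y)$ by $\min\{\ell(y),\ell(x)+w(x,y)\}$. One pass relaxes all edges. To \emph{close} $\ell$ under a set of stored edges is to relax them until nothing changes, which needs no pass.

\begin{definition}
A class of graphs \emph{has exponent $\alpha$} if, for every graph in the class with $N\le n$ vertices, any $Q\le N$ labelings can be completed with high probability in $\tO((N/Q)^{\alpha})$ passes and $\tO(NQ)$ space.
\end{definition}

\paragraph{Clustering in one pass.} A \emph{scale} is one of $2,4,8,\dots,r_{\max}$, where $r_{\max}$ is the least power of two above $L$. The next lemma plays the part of the clustering in \cite{BV21,TZ23}. It combines the spanner of \cite{FKMSZ05} with the ball growing of Awerbuch and Peleg \cite{AP90}, and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:cover}
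Let $F$ be an undirected graph on $N\le n$ vertices. In one pass and $\tO(N)$ space we can compute, for every scale $r$, a family $\mathcal C_r$ of vertex sets, called clusters, such that:
\begin{itemize}
\item every vertex $u$ has a designated \emph{home} in $\mathcal C_r$, containing all vertices within distance $r$ of $u$;
\item two vertices of a cluster in $\mathcal C_r$ are within distance $\kappa r$ in $F$, where $\kappa=O(\log^2n)$;
\item $\sum_{C\in\mathcal C_r}|C|\le 2N$.
\end{itemize}
\end{lemma}

\section{Exact Distances from Landmark Tables}\label{sec:land}

This section proves the lemma on which both theorems rest. Let $F$ be a directed graph on $b\le n$ vertices and let $t\ge1$. A \emph{$t$-table} of $F$ consists of two independent samples $S,S'\subseteq V(F)$, each containing every vertex independently with probability $1/t$, and of the values $\dist_F(c,v)$ and $\dist_F(v,c)$ for all $c\in S\cup S'$ and $v\in V(F)$.

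\begin{lemma}\label{lem:land}
Given a $t$-table of $F$, a labeling that does not depend on $S$ and $S'$ can be completed with high probability in two passes and $\tO(bt)$ additional space.
\end{lemma}

Tables themselves are built by completing labelings.

\begin{observation}\label{obs:table}
If $F$ and its reversal lie in a class with exponent $\alpha$, then a $t$-table of $F$ can be built in $\tO(t^\alpha)$ passes and $\tO(b+b^2/t)$ space.
\end{observation}
\begin{proof}
Let $q=\ceil{b/t}$. With high probability $|S\cup S'|=O(q\log n)$. Run $O(\log n)$ instances simultaneously on $F$ and on its reversal, with $q$ labelings each, and note that $b/q\le t$.
\end{proof}

\subsection{Algorithm description}

Let $a$ be the labeling and $d$ its completion. Write $\dist$ for $\dist_F$, and let $\mu=\ceil{c_0t\log n}$ for a large constant $c_0$. Each sample meets any fixed set of $\mu$ vertices with high probability.

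\paragraph{Step 1. Bounds.} For each $c\in S$, obtain $d(c)=\min_u(a(u)+\dist(u,c))$ from the table. Then compute, for every vertex $v$,
\[
\hi(v)=\min_{c\in S}\bigl(d(c)+\dist(c,v)\bigr),\qquad
\lo(v)=\max_{c\in S}\bigl(d(c)-\dist(v,c)\bigr).
\]
These may be $+\infty$ and $-\infty$, respectively. We have $\lo\le d\le\hi$.

\paragraph{Step 2. Budgets.} For a vertex $v$ and an integer $\theta$, define
\begin{align*}
\Out(v,\theta)&=\{y:\ \dist(v,y)<\infty,\ \ \theta+\dist(v,y)<\hi(y)\},\\
\In(v,\theta)&=\{x:\ \dist(x,v)<\infty,\ \ \lo(x)+\dist(x,v)\le\theta\}.
\end{align*}
As $\theta$ increases, the first set shrinks and the second grows. The algorithm does not know these sets, but the table determines their intersections with $S'$. Compute
\[
k(v)=\mu\cdot\Bigl(1+\max_\theta\ \min\bigl\{|\Out(v,\theta)\cap S'|,\ |\In(v,\theta)\cap S'|\bigr\}\Bigr).
\]

\paragraph{Step 3. First pass.} Each vertex $v$ keeps its $k(v)$ outgoing edges $(v,y)$ with the largest key $\hi(y)-w(v,y)$, and its $k(v)$ incoming edges $(x,v)$ with the smallest key $\lo(x)+w(x,v)$. It keeps all of them if there are fewer, and breaks ties by vertex name. Let $K$ be the set of kept edges.

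\paragraph{Step 4. Second pass.} Set $\ell=\min\{a,\hi\}$ and close it under $K$. Relax all edges in one pass, close $\ell$ under $K$ again, and output $\ell$.

\subsection{Space analysis}

The budget $k(v)$ estimates the quantity
\[
m(v)=\max_\theta\ \min\bigl\{|\Out(v,\theta)|,\ |\In(v,\theta)|\bigr\}.
\]

\begin{claim}\label{clm:sum}
With high probability, $\sum_v m(v)\le 2b\mu$.
\end{claim}
\begin{proof}
Considering separately $\theta\ge d(v)$ and $\theta\le d(v)-1$ gives
\[
m(v)\le|\Out(v,d(v))|+|\In(v,d(v)-1)|.
\]
Fix $y$, and list the vertices $v$ that reach $y$ in increasing order of $d(v)+\dist(v,y)$. The list does not depend on $S$. If $y\in\Out(v,d(v))$, then the value of $v$ is less than $\hi(y)$, so $v$ precedes every member of $S$ in the list. With high probability at most $\mu$ vertices do so. Summing over $y$ shows that $\sum_v|\Out(v,d(v))|\le b\mu$.

Next fix $x$, and list the vertices $v$ reachable from $x$ in decreasing order of $d(v)-\dist(x,v)$. If $x\in\In(v,d(v)-1)$, then the value of $v$ exceeds $\lo(x)$, so again $v$ precedes every member of $S$. Hence $\sum_v|\In(v,d(v)-1)|\le b\mu$.
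\end{proof}

\begin{claim}\label{clm:budget}
With high probability, $m(v)\le k(v)\le O(\log n)\cdot(\mu+m(v))$ for all $v$.
\end{claim}
\begin{proof}
Fix $S$. By monotonicity in $\theta$, there are $O(b^2)$ distinct sets $Z$ of the form $\Out(v,\theta)$ or $\In(v,\theta)$, and none depends on $S'$. With high probability each satisfies
\[
|Z|\le\mu\,(1+|Z\cap S'|)\qquad\text{and}\qquad |Z\cap S'|\le 2|Z|/t+O(\log n).
\]
For the first inequality, choose $\lfloor|Z|/\mu\rfloor$ disjoint subsets of $Z$ of size $\mu$; the sample meets them all. The second is a Chernoff bound. Apply both to the two sets at $(v,\theta)$, take the minimum, and maximize over $\theta$.
\end{proof}

Together the claims give $|K|\le2\sum_vk(v)=O(bt\log^2n)$. The remaining data take $O(b)$ words.

\subsection{Correctness analysis}

We have $\ell\ge d$ throughout. Fix a vertex, take a tight path to it from a vertex with $a=d$, and discard everything before the last vertex at which $\min\{a,\hi\}=d$. Call the rest $v_0,\dots,v_h$. Then $\ell(v_0)=d(v_0)$ at the start of Step 4, and $\hi(v_i)>d(v_i)$ for $i\ge1$.

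\begin{claim}\label{clm:one}
At most one edge of $v_0,\dots,v_h$ is missing from $K$.
\end{claim}
\begin{proof}
Put $O_i=\Out(v_i,d(v_i))$ and $I_i=\In(v_i,d(v_i))$. Since the path is tight, for all $x$ and $y$,
\begin{align*}
d(v_i)+\dist(v_i,y)&\le d(v_{i+1})+\dist(v_{i+1},y),\\
\dist(x,v_{i+1})-d(v_{i+1})&\le\dist(x,v_i)-d(v_i).
\end{align*}
Thus $O_{i+1}\subseteq O_i$ and $I_i\subseteq I_{i+1}$, and $\Delta_i=|O_i|-|I_i|$ is nonincreasing. Consider the edge $e=(v_i,v_{i+1})$.
\begin{itemize}
\item Case 1. $\Delta_i\le0$.

Then $|O_i|\le m(v_i)\le k(v_i)$. The outgoing key of $e$ is $\hi(v_{i+1})-w(e)>d(v_i)$. Every edge $(v_i,y)$ with a key at least as large satisfies $d(v_i)+w(v_i,y)<\hi(y)$, so $y\in O_i$. There are at most $k(v_i)$ such edges, including $e$. Hence $v_i$ keeps $e$.

\item Case 2. $\Delta_{i+1}\ge0$.

Then $|I_{i+1}|\le m(v_{i+1})\le k(v_{i+1})$. The incoming key of $e$ is $\lo(v_i)+w(e)\le d(v_{i+1})$. Every edge $(x,v_{i+1})$ with a key at most as large has $x\in I_{i+1}$. Hence $v_{i+1}$ keeps $e$.
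\end{itemize}
A missing edge therefore has $\Delta_i>0>\Delta_{i+1}$, and this holds for at most one $i$.
\end{proof}

In Step 4, the first closure makes $\ell$ correct up to the missing edge, the pass crosses that edge, and the second closure handles the rest of the path. This proves Lemma~\ref{lem:land}.

\section{Shortest Paths in Ordered DAGs}\label{sec:dag}

The goal of this section is the following lemma.

\begin{lemma}\label{lem:dag}
For every constant $\delta>0$, ordered DAGs have exponent $\alpha^*+\delta$.
\end{lemma}

\subsection{A simple algorithm with exponent $1/2$}

Let $F$ be an ordered DAG on $N$ vertices with $Q$ labelings, and put $x=N/Q$. Split the order into $t$ intervals $V_1,\dots,V_t$ of at most $b=\ceil{N/t}$ vertices, which we call \emph{blocks}. Let $a$ be one of the labelings and $d$ its completion. For $v\in V_j$ define the \emph{entry label}
\[
a_j(v)=\min\Bigl\{a(v),\ \min_{(u,v)\in E(F),\ u\notin V_j}\bigl(d(u)+w(u,v)\bigr)\Bigr\}.
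\]
Every $u$ in this formula lies in an earlier block. The vertices of a path that ends in $V_j$ lie first in earlier blocks and then in $V_j$. So the completion of $a_j$ in $F[V_j]$ is the restriction of $d$ to $V_j$.

We process the blocks in order, for all labelings at once. For each block, one pass computes the entry labels, and it remains to complete them. With $t=\ceil{\sqrt x}$ we can store all of $F[V_j]$, because $b^2=O(NQ)$. Hence ordered DAGs have exponent $1/2$.

\subsection{Completing the proof of Lemma~\ref{lem:dag}}

\begin{lemma}\label{lem:step}
If ordered DAGs have exponent $\alpha\in[0,1]$, then they have exponent $\beta=\frac1{3-\alpha}$.
\end{lemma}
\begin{proof}
Note that $1/3\le\beta\le1/2$. Use $t=\ceil{x^\beta}$ blocks, so that $t^3\ge x$ and $t^2\le4N$. Group them into \emph{batches} of $g=\ceil{t^3/x}$ consecutive blocks, the last batch possibly smaller.

On reaching a batch, build $t$-tables of all its blocks simultaneously, by Observation~\ref{obs:table}. Then process its blocks in order, completing the $Q$ entry labelings of each block simultaneously by Lemma~\ref{lem:land}. Finally discard the tables. The entry labelings are determined by the input, so they do not depend on the samples.

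\emph{Space.} Building one table takes $\tO(b+b^2/t)=\tO(N^2/t^3)$ space, so a batch takes $\tO(N^2/x)=\tO(NQ)$. Each of the $Q$ simultaneous uses of Lemma~\ref{lem:land} takes $\tO(bt)=\tO(N)$ space.

\emph{Passes.} Processing the blocks takes $3t=O(x^\beta)$ passes. There are at most $1+x/t^2\le2x^{1-2\beta}$ batches, and the tables of a batch take $\tO(t^\alpha)=\tO(x^{\alpha\beta})$ passes. The bound follows since $1-2\beta+\alpha\beta=\beta$.
\end{proof}

The map $\alpha\mapsto1/(3-\alpha)$ is increasing on $[0,1]$, where its only fixed point is $\alpha^*$. Its iterates $\frac12,\frac25,\frac5{13},\frac{13}{34},\dots$ decrease to $\alpha^*$. A constant number of applications of Lemma~\ref{lem:step} therefore proves Lemma~\ref{lem:dag}.

\section{Reachability in General Directed Graphs}\label{sec:dir}

We now prove Theorem~\ref{thm:dir}. A \emph{DAG call} finds the vertices reachable from a given set in an ordered DAG on at most $n$ vertices. It is the case of Lemma~\ref{lem:dag} with one labeling and zero weights.

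\begin{lemma}\label{lem:scc}
With high probability, the strongly connected components of a directed graph can be computed in topological order using $\tO(1)$ DAG calls, $\tO(1)$ further passes and $\tO(n)$ further space.
\end{lemma}

The splitting procedure below is a version of the directed low-diameter decomposition of \cite{BNW22}, in the parallel form of \cite{ABC24}. Related reductions from general graphs to DAGs are due to Haeupler, Jiang and Saranurak \cite{HJS}. We give all details needed for streams.

\subsection{Preparation and a subroutine}

We maintain an ordered partition of $V$ into \emph{groups}, each contained in a strongly connected component. Initially the groups are singletons, in any order. Contract each group to a \emph{node} and ignore loops. Give an edge length $0$ if it points forward in the order, and length $1$ if it points backward. For a set $U$ of nodes, let $\ball^+_U(x,r)$ be the set of nodes that $x$ reaches by a path inside $U$ of length at most $r$. Define $\ball^-_U(x,r)$ likewise for paths to $x$.

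\begin{observation}\label{obs:balls}
Suppose we are given disjoint sets $U$ of nodes, and in each of them some centers $x$ with integer radii $0\le r_x\le\rho$. Then the unions $\bigcup_x\ball^+_U(x,r_x)$, for all $U$, can be computed with $O(\rho+1)$ DAG calls and passes. The same holds for $\ball^-$.
\end{observation}
\begin{proof}
Ignore edges that do not lie inside one of the sets. The remaining forward edges form an ordered DAG. Let $Z_{\rho+1}=\emptyset$. For $i=\rho,\dots,0$, take $Z_{i+1}$, its out-neighbors and the centers of radius $i$, and let $Z_i$ be the set reachable from these in the DAG. By induction, $Z_i$ is the union of the balls of radius $r_x-i$ around the centers with $r_x\ge i$. Output $Z_0$.
\end{proof}

\subsection{Algorithm description}

Let $h=\ceil{\log_{8/7}n}$, $\lambda=1/(4h)$ and $R=\ceil{c_0\lambda^{-1}\log n}$ for a large constant $c_0$. A \emph{random radius} is an integer $r\ge0$ with $\Pr[r\ge i]=(1-\lambda)^i$. It is at most $R$ with high probability, and $\Pr[r=i]=\lambda\Pr[r\ge i]$.

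The algorithm runs $\ceil{c_0\log n}$ \emph{rounds}. Nodes and lengths stay fixed within a round. The round keeps an ordered list of \emph{parts}, starting with one part that contains all nodes. A part is \emph{finished} if it is a single node or has been marked as finished. In each \emph{step}, all unfinished parts $U$ are split simultaneously, as follows.

Sample $O(\log n)$ nodes of $U$ uniformly and independently, and compute both of their balls of radius $R$. With high probability this estimates $|\ball^+_U(x,R)|/|U|$ and $|\ball^-_U(x,R)|/|U|$ to within $0.05$, for every $x\in U$. Call $x$ \emph{out-light} if the first estimate is at most $0.7$, and \emph{in-light} if the second is.

\paragraph{Case 1. Some node $c$ is neither out-light nor in-light.} Draw a random radius $r$, and let $A=\ball^+_U(c,R+r)$ and $A'=\ball^-_U(c,R+r)$. Replace $U$ by
\[
U\setminus A,\qquad A\cap A',\qquad A\setminus A'
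\]
in this order, omitting empty sets. Mark $A\cap A'$ as finished.

\paragraph{Case 2. Every node is out-light or in-light.} Suppose that at least half of the nodes are out-light, and list them as $x_1,x_2,\dots$. Draw independent random radii $r_1,r_2,\dots$. By binary search, find the least $j$ such that $A=\bigcup_{i\le j}\ball^+_U(x_i,r_i)$ has at least $|U|/8$ nodes. It exists because each ball contains its center. Replace $U$ by $U\setminus A$ followed by $A$. If instead more than half of the nodes are in-light, use those nodes and $\ball^-$, and put $A$ first.

\medskip
When all parts are finished, each part becomes one group, and the list gives the new order. All nodes of $A\cap A'$ reach $c$ and are reached from $c$. So every group still lies in one strongly connected component.

\subsection{Correctness and pass analysis}

\begin{claim}
With high probability, a round ends within $h$ steps.
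\end{claim}
\begin{proof}
In Case 1, both $A$ and $A'$ have at least $0.65|U|$ nodes, so each new unfinished part has at most $0.35|U|$. In Case 2, the last ball has at most $\frac34|U|$ nodes, so $\frac18|U|\le|A|\le\frac78|U|$. Thus unfinished parts shrink by a factor of $7/8$ in each step.
\end{proof}

We declare failure if a round needs more than $h$ steps or a random radius exceeds $R$. By Observation~\ref{obs:balls}, the whole algorithm then uses $\tO(1)$ DAG calls and passes. Say that a split \emph{cuts} an edge $(u,v)$ inside $U$ if it places $v$ in an earlier part than $u$.

\begin{claim}
A split cuts no edge of length $0$. Conditioned on all earlier steps, it cuts a given edge of length $1$ with probability at most $2\lambda$.
\end{claim}
\begin{proof}
A cut edge leaves a ball $\ball^+$ or enters a ball $\ball^-$, which an edge of length $0$ cannot do. An edge $(u,v)$ of length $1$ leaves a ball $\ball^+$ only if the radius equals the distance from the center to $u$. In Case 1 this has probability at most $\lambda$, and so does the symmetric event for $A'$.

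In Case 2, by symmetry consider out-light centers. Let $\mathcal E_i$ be the event that the $i$th ball is the first in the entire list to contain $u$. If $(u,v)$ is cut, then for some $i$ the event $\mathcal E_i$ holds and $r_i$ equals the distance from $x_i$ to $u$. Given $\mathcal E_i$, that equality has probability $\lambda$. The events $\mathcal E_i$ are disjoint, so the edge is cut with probability at most $\lambda$.
\end{proof}

The backward edges of the new order are exactly the edges cut during the round. Hence no edge becomes backward, and a backward edge survives a completed round with probability at most $2\lambda h=1/2$. After the last round, with high probability no backward edge remains. Then no cycle meets two groups, so the groups are the strongly connected components, in topological order. This proves Lemma~\ref{lem:scc}.

\subsection{Completing the proof of Theorem~\ref{thm:dir}}

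Use Lemma~\ref{lem:dag} with $\delta/2$ to absorb logarithmic factors. Part 1 is Lemma~\ref{lem:scc}. For part 3, part 1 supplies a topological order, and Lemma~\ref{lem:dag} applies.

For part 2, one more DAG call on the contracted graph finds the vertices reachable from $s$. To obtain a tree, in this call and in every use of Observation~\ref{obs:balls}, record for each newly reached node an edge of $G$ through which it is reached. After a DAG call this takes one pass: by acyclicity, any incoming DAG edge from a reached node will do. In total we record $\tO(n)$ edges. By induction over the rounds, the vertices of each group reach one another along recorded edges. So $s$ reaches the same vertices along recorded edges as in $G$, and we extract the tree in memory.

\begin{proof}[Proof of Corollary~\ref{cor:match}]
By \cite{AJJST22}, for every $\varepsilon\in(0,1)$ a $(1-\varepsilon)$-approximate maximum bipartite matching can be computed in $\tO(1/\varepsilon)$ passes and $\tO(n)$ space. At most $\varepsilon n$ augmentations make it maximum. To find one, direct unmatched edges from left to right and matched edges from right to left, and apply part 2 from a new source joined to the free left vertices. With $\alpha=\alpha^*+\delta$ and $\varepsilon=n^{-(1+\alpha)/2}$, the total is $\tO(n^{(1+\alpha)/2})$ passes. Finally, $(1+\alpha^*)/2<0.691$.
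\end{proof}

\section{Exact Shortest Paths in Undirected Graphs}\label{sec:undir}

We prove Theorem~\ref{thm:undir} by reducing a completion to completions inside small clusters, and then giving those clusters landmark tables.

\subsection{Advancing through small clusters}

\begin{lemma}\label{lem:sweep}
Let $F$ be an undirected graph on $N$ vertices, given with the clusters of Lemma~\ref{lem:cover}, and let $B\ge1$. A labeling of $F$ can be completed deterministically in $\tO(1+N/B)$ phases and $\tO(N)$ space of its own. A phase consists of one pass and of completing one labeling in each graph $F[C]$, for a family of clusters $C$ of total size at most $B$.
\end{lemma}
\begin{proof}
Let $a$ be the labeling and $d$ its completion. We keep an integer $\theta$ and estimates $d\le\ell\le a$, with the following invariant:
\begin{quote}
if $d(u)<\theta$, then $\ell(u)=d(u)$, and $\ell(v)\le d(u)+w(u,v)$ for every edge $(u,v)$.
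\end{quote}
Initially $\theta=0$ and $\ell=a$. We stop when $\theta>L$, and then $\ell=d$.

For a scale $r$, let $\mathcal A_r\subseteq\mathcal C_r$ be the set of homes of the vertices $u$ with $\theta\le\ell(u)<\theta+r$. A phase chooses the largest scale $r$ for which $\mathcal A_r$ has total size at most $B$. If there is none, it sets $r=1$ and $\mathcal A_1=\emptyset$. For each $C\in\mathcal A_r$, it completes the restriction of $\ell$ in $F[C]$. It lowers each estimate to the least value found, relaxes all edges in one pass, and adds $r$ to $\theta$.

\emph{Correctness.} Let $\theta\le d(v)<\theta+r$. Take a tight path to $v$ from a vertex with $a=d$, and let $u$ be its first vertex with $d(u)\ge\theta$. By the invariant, $\ell(u)=d(u)$ at the start of the phase. The subpath from $u$ to $v$ has length less than $r$. If $r=1$, then $u=v$, since weights are positive. Otherwise the subpath lies in the home of $u$, which belongs to $\mathcal A_r$. In both cases $\ell(v)=d(v)$ before the pass, and the pass restores the invariant.

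\emph{Number of phases.} A phase with $r=r_{\max}$ is the last. In any other phase, $\mathcal A_{2r}$ has total size more than $B$. Charge $|C|$ to each $C\in\mathcal A_{2r}$.

When $C\in\mathcal C_{2r}$ is charged, it contains a vertex $u$ with $\theta\le\ell(u)<\theta+2r$. The invariant gives $\theta\le d(u)<\theta+2r$. The values of $d$ on $C$ differ by at most $2\kappa r$, so $\theta$ lies in an interval of length $O(\kappa r)$ that depends only on $C$. Every phase that charges $C$ increases $\theta$ by $r$. Hence $C$ is charged $O(\kappa)$ times. The total charge over all clusters and scales is $O(\kappa N\log n)$, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:mid}
Suppose undirected graphs have exponent $\alpha$, and let $B,t\ge1$. Then $Q$ labelings of an undirected graph on $N$ vertices can be completed with high probability in
\[
\tO\bigl(N/B+t^\alpha\bigr)\ \text{passes}\qquad\text{and}\qquad\tO\bigl(NB/t+QN+QBt\bigr)\ \text{space}.
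\]
\end{lemma}
\begin{proof}
Compute the clusters of Lemma~\ref{lem:cover}. Build $t$-tables of $F[C]$, simultaneously for all clusters $C$ with $|C|\le B$. By Observation~\ref{obs:table}, this takes $\tO(t^\alpha)$ passes and $\sum_C\tO(|C|+|C|^2/t)=\tO(N+NB/t)$ space.

Now run Lemma~\ref{lem:sweep} for all $Q$ labelings simultaneously, using Lemma~\ref{lem:land} for the completions inside clusters. A phase takes three passes and $\tO(N+Bt)$ space per labeling. The labelings that occur in an error-free run are determined by the input and the clusters. They do not depend on the samples, so with high probability Lemma~\ref{lem:land} succeeds on all of them.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:undir}}

The recursion starts from the following form of Elkin's trade-off \cite{Elk17}.

\begin{claim}
Undirected graphs have exponent $1$.
\end{claim}
\begin{proof}
Store the $Q$ lightest edges at each vertex. For all labelings at once, alternate between closing under the stored edges and relaxing all edges in a pass. It suffices to show that a shortest path has $O(N\log n/Q)$ edges that are not stored.

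Direct the path. If $e=(u,v)$ is not stored, then $u$ has $Q$ neighbors joined to it by edges of weight at most $w(e)$. Call them the \emph{witnesses} of $e$. Suppose one vertex is a witness of $e_1,\dots,e_k$, in path order, and let $j\ge3$. The subpath between the tails of $e_1$ and $e_j$ contains $e_1,\dots,e_{j-1}$ and has length at most $w(e_1)+w(e_j)$. So $w(e_j)\ge w(e_2)+\dots+w(e_{j-1})$, which implies $w(e_j)\ge2^{j-3}$ and $k=O(\log n)$. Counting pairs of an edge and a witness proves the claim.
\end{proof}

\begin{claim}
Undirected graphs have exponent $1/2$.
\end{claim}
\begin{proof}
Apply Lemma~\ref{lem:mid} with $\alpha=1$, $t=\ceil{\sqrt{N/Q}}$ and $B=\ceil{N/t}$. Then $N/B\le t$, $Bt\le2N$ and $NB/t\le2NQ$.
\end{proof}

Apply Lemma~\ref{lem:mid} once more, with $\alpha=1/2$, $Q=1$, $B=n^{3/5}$ and $t=n^{2/5}$. It completes a labeling of any undirected graph on at most $n^{4/5}$ vertices in $\tO(n^{1/5})$ passes and $\tO(n)$ space.

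Finally, cluster the input graph and run Lemma~\ref{lem:sweep} on it with size bound $n^{4/5}$. There are $\tO(n^{1/5})$ phases. In each phase, the disjoint union of the graphs $G[C]$ has at most $n^{4/5}$ vertices, so the preceding algorithm performs all completions of the phase together. We obtain the distances from $s$ in $\tO(n^{2/5})$ passes and $\tO(n)$ space. One more pass selects, for every reachable $v\ne s$, an edge $(u,v)$ with $\dist(s,u)+w(u,v)=\dist(s,v)$. These edges form a shortest-path tree, and Theorem~\ref{thm:undir} follows.

\appendix
\section{Proof of Lemma~\ref{lem:cover}}\label{app}

Divide the edges into $O(\log n)$ classes, with weights in $[2^i,2^{i+1})$. During the pass, keep an edge unless its endpoints are already joined by at most $2\ceil{\log_2n}$ kept edges of its class. The kept edges of a class have girth more than $2\ceil{\log_2n}$, so there are $O(N)$ of them by the Moore bound. The graph $H$ of all kept edges satisfies $\dist_F\le\dist_H\le\sigma\cdot\dist_F$, where $\sigma=4\ceil{\log_2n}$.

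The rest is done in memory. Fix a scale $r$, and let $\ball(u)$ be the ball of radius $\sigma r$ around $u$ in $H$. It contains every vertex within distance $r$ of $u$ in $F$. While some vertex $c$ has no home, set $Y=\ball(c)$ and do the following.
\begin{enumerate}
\item Let $X$ be the set of vertices $u$ without a home such that $\ball(u)$ meets $Y$. Let $Z=\bigcup_{u\in X}\ball(u)$.
\item If $|Z|>2|Y|$, set $Y=Z$ and return to step 1. Otherwise add $Z$ to $\mathcal C_r$, make it the home of every vertex of $X$, and call $Y$ its \emph{kernel}.
\end{enumerate}
The set $Y$ is always a union of balls of vertices without a home, one of which is $c$. So $c\in X$, the process ends, and every home contains the required ball.

The set $Y$ doubles at most $\log_2N$ times, and each execution of step 1 increases the distance from $c$ by at most $2\sigma r$. Thus any two vertices of $Z$ are within distance $O(r\log^2n)$.

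Once a cluster is added, the ball of every vertex still without a home avoids its kernel. Hence the kernels are pairwise disjoint. Each cluster is at most twice as large as its kernel, so the total size is at most $2N$.

\end{document}
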